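\documentclass[11pt]{amsproc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\SU{{\rm SU}}
\def\PU{{\rm PU}}
\def\U{{\rm U}}
\def\F{{\mathbf F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\er}{er}

\title[Equations of arbitrary content]{A local method to solve equations of arbitrary content in unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $v$ be any non-trivial word in a free group. We show that $e^{iX}$ is a value of $v$ in $\SU(n)$ whenever the traceless Hermitian matrix $X$ is small and its spectrum is not concentrated on boundedly many eigenvalues. If the normalized trace norm of $X$ is comparable to its operator norm, then the required smallness does not depend on $n$. These values survive continuous perturbations of the word map, so that the result applies to equations with small coefficients and arbitrary non-trivial content. It also follows that all high powers of $v$ are surjective on all the groups $\SU(n)$. The proof combines representations of Bieberbach groups, a stability estimate for flags, and Brouwer's fixed point theorem.
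\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Topology offers two ways to show that an equation has a solution. One can prove that the map in question has non-zero degree, so that it takes every value. Or one can find a region on which the map has non-zero local degree, so that it takes the values in some smaller set and continues to do so after a perturbation. For equations in unitary groups, the first way was opened by Gerstenhaber and Rothaus \cite{GR}, who treated words with a non-zero exponent sum. Klyachko and Thom \cite{KT} carried it one step down the lower central series, by computations in the cohomology of $\PU(p)$. They asked whether every non-trivial word map on $\PU(n)$ is homotopically surjective for large $n$. This is a strong form of Larsen's question on the surjectivity of word maps.

In this paper we follow the second way. It works for every non-trivial word, however deep it lies in the derived series, and it needs no divisibility assumption on $n$. The obstacle is that the word map is never a submersion at the points that we use: its differential may miss a whole algebra of block diagonal matrices. We show that the freedom to conjugate the target makes up for this, with estimates that depend only on the number of blocks.

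Our main result, Theorem \ref{main}, exhibits an explicit region near the neutral element of $\SU(n)$ which consists of stable values of the word map. It falls short of an answer to Larsen's question for $\PU(n)$. It says nothing about elements far from the neutral element, except for high powers of a word. For words in the second derived subgroup, it also leaves out perturbations of scalars of bounded rank.

\vspace{0.2cm}

Section \ref{sec:results} describes earlier work and states the results. Section \ref{sec:prep} contains the two technical ingredients, one about Fox derivatives and one about flags. Section \ref{sec:solv} combines them and ends with some remarks and a question.

\section{The main results}\label{sec:results}

\subsection{Word maps and equations}

Let $\F$ be the free group on $x_1,\dots,x_r$. We write $H'$ and $H''$ for the first two derived subgroups of a group $H$. The \emph{content} of a word with coefficients $w\in G\ast\F$ is its image in $\F$.

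Nitsche and Thom \cite{NT} proved that an equation with non-trivial content over a hyperlinear group has a solution in some overgroup. As they point out, Howie's conjecture removes the assumption on the group, and a proof of that conjecture is given in the preprint \cite{OAI}. These results do not provide a solution in the group of coefficients itself.

For $G=\SU(n)$ the latter problem is difficult already for equations $v(x_1,\dots,x_r)=g$ with $1\ne v\in\F$. By Borel's dominance theorem \cite{Bo}, the set $v(\SU(n))$ of values has non-empty interior. Thom \cite{Th} showed that for fixed $n$ it can nevertheless be arbitrarily small. Elkasapy and Thom \cite{ET} proved surjectivity for $v\notin\F''$ under divisibility restrictions on $n$. For arbitrary $v\neq 1$ and large $n$, every element is a product of two values \cite{HLS}, and the values are asymptotically dense in the normalized rank metric \cite{ST}. Near the neutral element, the commutator map was studied by D'Andrea and Maffei \cite{DM}, who showed that small elements of a compact semisimple group are commutators of small elements.

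\subsection{Statement of the main results}

Let $\mathfrak h_n$ be the space of traceless Hermitian $n\times n$ matrices. We denote the operator norm by $\|X\|$ and the unnormalized trace norm by $\|X\|_1$. The \emph{effective rank} of $0\ne X\in\mathfrak h_n$ is
$$\er(X):=\|X\|_1/\|X\|\in[2,n].$$

For $1\neq v\in\F'$, let $d(v)$ be the least index of a normal subgroup $H\subseteq\F$ with $v\in H'\setminus H''$. It is finite by Lemma \ref{cover}. For $v\notin\F'$ put $d(v)=1$. Thus $d(v)=1$ for all $v\notin\F''$.

\begin{theorem}\label{main}
For every non-trivial $v\in\F$ there is a constant $C\geq 1$ with the following property. Let $n\geq 2$, and let $0\neq X\in\mathfrak h_n$ satisfy
\begin{equation}\label{hyp}
\er(X)\geq 48\,(d(v)-1)\qquad\text{and}\qquad \|X\|\leq \frac1C\left(\frac{\er(X)}{n}\right)^{C}.
\end{equation}
Then $e^{iX}\in v(\SU(n))$. More generally, let $\Gamma\colon\SU(n)^r\to\mathfrak h_n$ be continuous with $\|\Gamma(x)\|\leq\|X\|_1/(Cn)$ for all $x$. Then the equation
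$$v(x)\,e^{i\Gamma(x)}=e^{iX}$$
has a solution $x\in\SU(n)^r$.
\end{theorem}

The second assertion is a local substitute for homotopical surjectivity. It gives the following statement about equations with coefficients. Here the constants depend neither on the dimension nor on the length of the equation, but only on its content and on $\varepsilon$.

\begin{corollary}\label{eqs}
For every non-trivial $v\in\F$ and every $\varepsilon>0$ there are $\delta>0$ and $n_0$ such that the following holds for all $n\geq n_0$. Let $0\ne X\in\mathfrak h_n$ satisfy $\|X\|\leq\delta$ and $\er(X)\geq\varepsilon n$. Let $w\in\SU(n)\ast\F$ have content $v$ and coefficients $e^{iA_1},\dots,e^{iA_s}$, listed with repetitions, where $A_j\in\mathfrak h_n$ and $\sum_j\|A_j\|\leq\delta\|X\|$. Then $w(x)=e^{iX}$ can be solved in $\SU(n)$.
\end{corollary}

If $v\notin\F''$, the first condition in \eqref{hyp} is empty.

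\begin{corollary}\label{nbhd}
If $v\notin\F''$, then $v(\SU(n))$ is a neighborhood of the neutral element for every $n$. It contains $e^{iX}$ for all $X\in\mathfrak h_n$ with $\|X\|\leq C^{-1}n^{-C}$.
\end{corollary}

Finally, the uniformity in $n$ has a global consequence.

\begin{corollary}\label{powers}
For every non-trivial $v\in\F$ there is $m_0$ such that $v^m$ is surjective on $\SU(n)$ for all $m\geq m_0$ and all $n$.
\end{corollary}

\section{Fox derivatives and flags}\label{sec:prep}

The use of monomial matrices and Fox derivatives in this subject goes back to Got\^o's method, as developed in \cite{ET} and \cite{ST}. In particular, the idea of passing to a solvable quotient in which the word vanishes but its derivative does not is used in \cite{ST}. The relation between stability of flags and Hermitian matrices with prescribed spectra is due to Kempf and Ness \cite{KN} and Alexander Klyachko \cite{Kl}. We need quantitative forms of both ideas.

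\subsection{A Bieberbach quotient}

Let $\partial_1,\dots,\partial_r\colon\Z[\F]\to\Z[\F]$ be the left Fox derivatives. We use the following classical facts.

\begin{enumerate}
\item[(a)] If $N\subseteq\F$ is normal, then $u\in\F$ lies in $N'$ if and only if all $\partial_ju$ vanish in $\Z[\F/N]$, see \cite{Fox}.
\item[(b)] Free solvable groups are residually finite \cite{Gr}.
\item[(c)] If $N\subseteq\F$ is normal, then $\F/N'$ is torsion-free \cite{Hi}.
\item[(d)] The complex group algebra of a torsion-free virtually polycyclic group has no zero divisors \cite{FS}.
\end{enumerate}

\begin{lemma}\label{cover}
If $1\ne v\in\F'$, there is a normal subgroup $H\subseteq\F$ of finite index with $v\in H'\setminus H''$.
\end{lemma}

\begin{proof}
Suppose that $N$ is the intersection of a decreasing sequence of normal subgroups $H_m$. A non-zero element of $\Z[\F/N]$ remains non-zero in $\Z[\F/H_m]$ for large $m$. Hence $N'=\bigcap H_m'$ by (a). Applying this again gives $N''=\bigcap H_m''$.

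The derived series of $\F$ has trivial intersection, so it has a term $N$ with $v\in N'\setminus N''$. By (b), we can choose the $H_m$ of finite index. Then $H=H_m$ works for large $m$.
\end{proof}

From now on we fix $1\neq v\in\F'$ and such a subgroup $H$ of index $d=d(v)$. Put $B=\F/H'$ and $A=H/H'$. Thus $A$ is a free abelian normal subgroup of finite rank and of index $d$ in $B$. The word $v$ is trivial in $B$. By (a), after renumbering the generators, the image $a\in\Z[B]$ of $\partial_1v$ is non-zero.

For a character $\chi$ in the compact torus $\widehat A$, let
$$\rho_\chi={\rm Ind}_A^B\chi\colon B\to\U(d),$$
written in the basis given by a fixed transversal. Its matrix entries are Laurent polynomials in $\chi$.

\begin{lemma}\label{det}
The Laurent polynomials
$$p_0(\chi)=\det\rho_\chi(a)\qquad\text{and}\qquad p(\chi,\psi)=\det\,(\rho_\chi\otimes\overline{\rho_\psi})(a)$$
are non-zero.
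\end{lemma}

\begin{proof}
The ring $\C[B]$ is a free right $\C[A]$-module of rank $d$. By (c) and (d), left multiplication by $a$ is an injective endomorphism of this module. Its determinant is therefore a non-zero element of $\C[A]$, and this element is $p_0$.

For the trivial character $\psi=1$, the representation $\rho_1$ is trivial on $A$. Hence $\rho_\chi\otimes\overline{\rho_1}\cong\rho_\chi^{\oplus d}$, and so $p(\chi,1)=p_0(\chi)^d$.
\end{proof}

\subsection{The differential off the diagonal}

Consider an orthogonal decomposition $\C^n=V_0\oplus\dots\oplus V_K$. Let $E$ be the map which replaces a matrix by its block diagonal part. It is a contraction for the operator norm. Put
$$\mathfrak d=E(\mathfrak h_n),\qquad \mathfrak o=(1-E)(\mathfrak h_n).$$
For a representation $\rho\colon B\to\U(n)$ and $a=\sum_g a_g\,g$, define
$$L_\rho(Z)=\sum_g a_g\,\rho(g)Z\rho(g)^{-1}.$$

\begin{proposition}\label{offdiag}
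There is a constant $C_1=C_1(v)$ with the following property. Let $K\geq1$, and suppose that $d$ divides $\dim V_j$ for $1\leq j\leq K$. Then there is a block diagonal representation $\rho\colon B\to\U(n)$ such that $L_\rho\colon\mathfrak o\to\mathfrak o$ is bijective and
$$\|L_\rho^{-1}(Y)\|\leq C_1K^{C_1}\|Y\|\qquad\text{for all }Y\in\mathfrak o.$$
\end{proposition}

\begin{proof}
For a non-zero Laurent polynomial $f$ on a torus there are $c,\alpha>0$ such that $\{|f|\leq\eta\}$ has Haar measure at most $c\eta^\alpha$ for all $\eta>0$. In one variable this follows by factoring $f$. In general it follows by induction, treating separately the points where the leading coefficient in the last variable has modulus at most $\eta^{1/2}$.

Fix $c,\alpha$ that work for both $p_0$ and $p$, and put $\eta=(2cK^2)^{-1/\alpha}$. Choose $\chi_1,\dots,\chi_K$ independently at random. With positive probability, all the $K^2$ inequalities
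\begin{equation}\label{sep}
|p_0(\chi_j)|>\eta,\qquad |p(\chi_j,\chi_l)|>\eta\quad(j\neq l)
\end{equation}
hold. Fix such a choice. Let $\rho$ be trivial on $V_0$, and equal to $\rho_{\chi_j}\otimes1$ on $V_j=\C^d\otimes\C^{m_j}$ for $j\geq1$.

The map $L_\rho$ preserves each block ${\rm Hom}(V_l,V_j)$. For $j\ne l$, it acts there as $M_{jl}\otimes{\rm id}$, where $M_{jl}$ is one of the matrices
$$(\rho_{\chi_j}\otimes\overline{\rho_{\chi_l}})(a),\qquad\rho_{\chi_j}(a),\qquad\overline{\rho_{\chi_l}(a)}.$$
The size and the entries of these matrices are bounded in terms of $v$. By \eqref{sep} and Cramer's rule, the entries of $M_{jl}^{-1}$ have modulus at most $c'/\eta$, with $c'=c'(v)$.

So the inverse of $L_\rho$ on this block is a linear combination, with coefficients of modulus at most $c'/\eta$, of at most $d^4$ maps $Y\mapsto(e\otimes1)Y(e'\otimes1)$, where $e$ and $e'$ are matrix units. Each of these maps is a contraction. Summing over the blocks gives the bound $(K+1)^2d^4c'/\eta$, which is polynomial in $K$. Since the $a_g$ are real, $L_\rho$ commutes with taking adjoints, and hence so does its inverse.
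\end{proof}

\subsection{Flags in general position}

Assume now that $\dim V_j\leq b$ for all $j$. Call a subspace $W\subseteq\C^n$ \emph{split} if $W=\bigoplus_j(W\cap V_j)$. For $0\leq k\leq n$ we write $k^*=\min(k,n-k)$.

\begin{lemma}\label{flag}
There is a complete flag $F_1\subset\dots\subset F_{n-1}\subset\C^n$ such that for all $k$ and all split subspaces $W$, with $e=\dim W$,
$$\frac{ke}{n}-\dim(F_k\cap W)\ \geq\ \frac{e^*}{n}\left(\frac{k^*}{3}-2(b-1)\right).$$
\end{lemma}

\begin{proof}
The split subspaces with $\dim(W\cap V_j)=e_j$ form a product of Grassmannians. Its dimension is
$$\sum_je_j(\dim V_j-e_j)\leq(b-1)e^*.$$
Indeed, in each non-zero summand both factors are at most $b-1$.

For fixed $W$, the $k$-dimensional subspaces which meet $W$ in dimension $\alpha$ form a subvariety of codimension $\alpha(n-e-k+\alpha)$ in the Grassmannian. If this number exceeds $(b-1)e^*$, then the union of these subvarieties over all split $W$ of dimension $e$ is not Zariski dense. There are finitely many choices of $k,e,\alpha$, and the flag variety is irreducible. So we can choose a flag that avoids all these unions.

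Now fix $k$ and a split subspace $W$. Put
$$\alpha=\dim(F_k\cap W),\quad\beta=k-\alpha,\quad\gamma=e-\alpha,\quad\omega=n-e-k+\alpha.$$
These numbers are non-negative, and $\alpha\omega\leq(b-1)e^*$ by the choice of the flag. The table $\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\omega\end{smallmatrix}\right)$ has row sums $k,n-k$ and column sums $e,n-e$. We claim that
$$k^*e^*\leq3(\alpha\omega+\beta\gamma).$$
Both sides are unchanged if we exchange the rows or the columns, so for this claim we may assume that $\alpha$ is the largest entry. Then $k^*e^*\leq(\gamma+\omega)(\beta+\omega)\leq\beta\gamma+3\alpha\omega$, as required. It follows that
$$ke-n\alpha=\beta\gamma-\alpha\omega\geq\tfrac13k^*e^*-2\alpha\omega\geq e^*\left(\tfrac13k^*-2(b-1)\right).\qedhere$$
\end{proof}

\subsection{Moving the diagonal blocks}

The next proposition says that, as $X$ moves in its conjugacy class, its diagonal blocks surround a ball in the operator norm. We write $\|S\|_2=\tr(S^2)^{1/2}$.

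\begin{proposition}\label{diag}
Let $0\neq X\in\mathfrak h_n$ satisfy $\er(X)\geq48(b-1)$, and put $\kappa=\|X\|_1/(24n)$. There are a continuous map $U\colon\mathfrak d\to\U(n)$ and a number $T>0$ such that $X(S):=U(S)XU(S)^*$ satisfies
$$\tr\big(X(S)S\big)>\tr(DS)$$
for all $S,D\in\mathfrak d$ with $\|S\|_2=T$ and $\|D\|\leq\kappa$.
\end{proposition}

\begin{proof}
Let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $X$, and put $g_k=\lambda_k-\lambda_{k+1}$. Let $(F_k)$ be the flag from Lemma \ref{flag}. We denote by $P_W$ the orthogonal projection onto a subspace $W$. Define
$$X(S)=\sum_{k=1}^{n-1}g_k\left(P_{e^SF_k}-\frac kn\right).$$
This matrix has the same eigenvalues as $X$. Fix a basis adapted to the flag, and apply the Gram--Schmidt process to its image under $e^S$. This gives an orthonormal eigenbasis of $X(S)$ depending continuously on $S$, and hence the map $U$.

We have $\sum_kg_k\leq2\|X\|$. Since $\|P_{F_k}-k/n\|_1=2k(n-k)/n\leq2k^*$, we also have $\|X\|_1\leq2\sum_kg_kk^*$. For a split subspace $W$ of dimension $e$, Lemma \ref{flag} now gives
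\begin{equation}\label{mu}
\mu(W):=\sum_kg_k\left(\frac{ke}n-\dim(F_k\cap W)\right)\geq\frac{e^*}n\left(\frac{\|X\|_1}6-4(b-1)\|X\|\right)\geq2\kappa e^*.
\end{equation}

Fix $0\neq S\in\mathfrak d$. For $c\in\R$, let $W_c$ be the sum of the eigenspaces of $S$ with eigenvalue at most $c$. This subspace is split. Put
$$N(S)=\int_\R(\dim W_c)^*\,dc.$$
The function $N$ is continuous, positively homogeneous, and positive on $\mathfrak d\setminus\{0\}$. If $s$ is the largest eigenvalue of $S$, then
\begin{equation}\label{layer}
S=s-\int_{-\infty}^sP_{W_c}\,dc.
\end{equation}
A traceless $D$ satisfies $|\tr(DP_W)|\leq\|D\|(\dim W)^*$. Therefore
\begin{equation}\label{DS}
\tr(DS)\leq\|D\|\,N(S).
\end{equation}

Next we study $\varphi_S(t)=\tr(X(tS)S)$. Let $\xi_k\in\Lambda^k\C^n$ be a Pl\"ucker vector of $F_k$. Then
$$\tr\big(P_{e^{tS}F_k}S\big)=\frac{d}{dt}\log\|(\Lambda^ke^{tS})\,\xi_k\|.$$
The squared norm is a positive combination of exponential functions of $t$, so its logarithm is convex. As $\tr S=0$, it follows that $\varphi_S$ is non-decreasing.

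Choose a basis of $F_k$ adapted to the filtration by the subspaces $F_k\cap W_c$. It shows that, as $t\to\infty$, the subspace $e^{tS}F_k$ converges to an $S$-invariant subspace $F_k^\infty$ with $\dim(F_k^\infty\cap W_c)=\dim(F_k\cap W_c)$ for all $c$. Using \eqref{layer} and \eqref{mu}, we get
$$\lim_{t\to\infty}\varphi_S(t)=\int_\R\mu(W_c)\,dc\geq2\kappa N(S).$$

The open sets $\{S:\varphi_S(t)>\kappa N(S)\}$ thus increase with $t$ and cover the unit sphere $\{\|S\|_2=1\}$ of $\mathfrak d$. By compactness one of them, say for $t=T>0$, contains this sphere. By homogeneity, $\tr(X(S)S)>\kappa N(S)$ whenever $\|S\|_2=T$. Together with \eqref{DS}, this proves the proposition.
\end{proof}

\section{Solvability of equations}\label{sec:solv}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $v\notin\F'$. Choose a variable with non-zero exponent sum and set the others equal to $1$. The map $x\mapsto v(x)e^{i\Gamma(x)}$ then becomes a self-map of $\SU(n)$ homotopic to a non-trivial power map. It has non-zero degree and is surjective, as in \cite{GR}. So we may assume that $v\in\F'$ and use the notation of Section \ref{sec:prep}.

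\smallskip
\emph{Step 1: the base point.} Write $R=\er(X)$. Let $b$ be the largest multiple of $d$ with $b\leq1+R/48$. By \eqref{hyp} we have $b\geq d$, and hence $b\geq R/96$. Also $n\geq d$, since $n\geq R\geq48(d-1)$.

Choose an orthogonal decomposition $\C^n=V_0\oplus\dots\oplus V_K$ with $\dim V_0<d$, in which the other summands have dimension divisible by $d$ and at most $b$. We can do this with
$$1\leq K\leq n/b+1\leq97n/R.$$
Proposition \ref{offdiag} gives a representation $\rho$ for which the inverse of $L=L_\rho$ on $\mathfrak o$ has norm at most
$$\Lambda:=C_1(97n/R)^{C_1}.$$
Proposition \ref{diag} gives $U$ and $T$, with $\kappa=R\|X\|/(24n)$.

Let $u_j\in\SU(n)$ be a scalar multiple of $\rho(x_j)$. For $Z\in\mathfrak o$ put
$$x(Z)=(e^{iZ}u_1,u_2,\dots,u_r)\in\SU(n)^r.$$
The scalars do not affect the value of $v$, because its exponent sums vanish. Thus $v(x(0))=1$. Expanding the product and using the definition of the Fox derivative, we obtain
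$$v(x(Z))=1+iL(Z)+O(\|Z\|^2)\qquad\text{for }\|Z\|\leq1.$$
The error is measured in the operator norm, and the implied constant depends only on the length of $v$.

\smallskip
\emph{Step 2: the error term.} For $S\in\mathfrak d$ put
$$y(Z,S)=U(S)^*x(Z)U(S),\qquad G(Z,S)=U(S)\,\Gamma(y(Z,S))\,U(S)^*,$$
and let $\gamma=\|X\|_1/(Cn)$. There are $\varepsilon_0,C_2>0$, depending only on $v$, such that the following holds if $\|Z\|\leq\varepsilon_0$ and $\gamma\leq\varepsilon_0$. The unitary $v(x(Z))e^{iG(Z,S)}$ has distance at most $1/2$ from $1$, and its principal logarithm gives
\begin{equation}\label{log}
v(x(Z))\,e^{iG(Z,S)}=e^{i(L(Z)+q(Z,S))},\qquad\|q(Z,S)\|\leq C_2(\|Z\|^2+\gamma),
\end{equation}
with $q$ continuous and Hermitian.

The matrix $q(Z,S)$ is traceless. Indeed, the path $t\mapsto v(x(tZ))e^{itG(Z,S)}$, $0\leq t\leq1$, starts at $1$, lies in $\SU(n)$, and stays within distance $1/2$ of $1$. The trace of its logarithm is continuous with values in $2\pi i\Z$, so it vanishes. Moreover, $L(Z)\in\mathfrak o$ is traceless.

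Put $\tau=4\Lambda\|X\|$. If $C$ is large enough in terms of $C_1$, $C_2$ and $\varepsilon_0$, then \eqref{hyp} implies
$$\tau\leq\varepsilon_0,\qquad\gamma\leq\varepsilon_0,\qquad16C_2\Lambda^2\|X\|\leq\frac R{48n},\qquad C_2\gamma\leq\frac\kappa2.$$
Consequently
\begin{equation}\label{q}
\|q(Z,S)\|\leq\kappa\leq\|X\|\qquad\text{whenever }\|Z\|\leq\tau.
\end{equation}

\smallskip
\emph{Step 3: the fixed point.} Consider the compact convex set
$$\Omega=\{(Z,S)\in\mathfrak o\times\mathfrak d:\ \|Z\|\leq\tau,\ \|S\|_2\leq T\}.$$
Let $\pi$ be the radial retraction of $\mathfrak d$ onto the ball $\{\|S\|_2\leq T\}$. Writing $q=q(Z,S)$, define
$$\Psi(Z,S)=\Big(L^{-1}(1-E)\big(X(S)-q\big),\ \ \pi\big(S-E(X(S)-q)\big)\Big).$$
By \eqref{q}, the first component has norm at most $\Lambda\cdot2\cdot2\|X\|=\tau$. So $\Psi$ maps $\Omega$ continuously to itself, and it has a fixed point $(Z,S)$ by Brouwer's theorem.

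Suppose that $S-E(X(S)-q)$ lies outside the ball. Then $\|S\|_2=T$ and $E(X(S)-q)=-tS$ for some $t>0$. Since $S$ is block diagonal, this gives
$$\tr(X(S)S)-\tr(E(q)S)=-tT^2<0.$$
But $E(q)\in\mathfrak d$ has norm at most $\kappa$, so this contradicts Proposition \ref{diag}.

Hence $E(X(S)-q)=0$. The first component of the fixed point equation now reads $L(Z)=X(S)-q$. By \eqref{log},
$$v(x(Z))\,e^{iG(Z,S)}=e^{iX(S)}.$$
Conjugating by $U(S)^*$ shows that $y=y(Z,S)$ satisfies $v(y)e^{i\Gamma(y)}=e^{iX}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{eqs}]
We may assume that $\varepsilon\leq1$. Take $n_0\geq48d(v)/\varepsilon$ and $\delta=\varepsilon^C/C$. Then \eqref{hyp} holds.

Replace each $A_j$ by $tA_j$, for $0\leq t\leq 1$. For every $x\in\SU(n)^r$, this gives a path in $\SU(n)$ from $v(x)$ to $w(x)$. Its length in the operator norm is at most
$$\sum_j\|A_j\|\leq\delta\|X\|\leq\|X\|_1/(Cn)\leq1.$$
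So $\Gamma(x)=-i\log(v(x)^{-1}w(x))$ is well defined, is continuous, and has norm at most $\|X\|_1/(Cn)$. It is traceless by continuity along the path. Now apply Theorem \ref{main}.
\end{proof}

Corollary \ref{nbhd} is the case $d(v)=1$ of Theorem \ref{main}, since $\er(X)\geq1$.

\begin{proof}[Proof of Corollary \ref{powers}]
Let first $n\geq192\,d(v)$. It suffices to treat diagonal $g\in\SU(n)$. Write $g=e^{iY}$ with $Y\in\mathfrak h_n$ diagonal and $\|Y\|\leq2\pi$. Let $J$ be a traceless diagonal matrix with entries $\pm1$, apart from one zero if $n$ is odd. Put
$$X=(Y+6\pi J)/m.$$
Then $(e^{iX})^m=g$ and $\|X\|\leq8\pi/m$. At least $n-1$ eigenvalues of $X$ have modulus at least $4\pi/m$, so $\er(X)\geq(n-1)/2\geq n/4$. Hence \eqref{hyp} holds as soon as $m\geq8\pi C4^C$, and then $g$ is a value of $v^m$.

Finitely many values of $n$ remain. By \cite{Bo}, the word map ${\rm SL}_n(\C)^r\to{\rm SL}_n(\C)$ is dominant. As $\SU(n)$ is Zariski dense, the word map on $\SU(n)$ is a submersion at some point. Its image is invariant under conjugation, so it contains a non-empty open subset of the diagonal torus. For all large $m$, the $m$-th powers of the elements of this subset fill the torus.
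\end{proof}

\subsection{Related results and remaining cases}

\begin{remark}
Theorem \ref{main} needs no regularity of the target. Let $P$ be a projection of rank $k$ with $1\le k\leq n/2$, and let $X=\theta(P-k/n)$ with $\theta\neq0$. Then $\er(X)=2k$. So the class of $e^{i\theta P}$ in $\PU(n)$ is a value of $v$ whenever
$$k\geq24(d(v)-1)\qquad\text{and}\qquad|\theta|\leq C^{-1}(2k/n)^C.$$
Such elements have only two eigenvalues, and dominance alone gives no information about them.
\end{remark}

\begin{remark}
Some lower bound on the effective rank is necessary in Proposition \ref{diag}. Its conclusion implies, by the argument of Step 3, that $X$ has a conjugate whose diagonal blocks vanish. For $X$ as in the previous remark, the associated Hermitian form is non-degenerate, and its isotropic subspaces have dimension at most $k$. Thus a block of size $b$ forces $\er(X)\geq2b$. So the hypothesis of Proposition \ref{diag} is optimal up to the numerical constant.
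\end{remark}

To reach targets of smaller effective rank, one would need information about the differential of the word map inside the diagonal blocks. We do not have such information for $v\in\F''$, and the simplest case that is left out is that of complex reflections.

\begin{question}
Let $1\neq v\in\F''$. Is $v(\SU(n))$ a neighborhood of the neutral element for all large $n$?
\end{question}

\end{document}
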